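\documentclass[12pt,twoside,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{para}[subsection]{}
\numberwithin{equation}{subsection}

\newcommand{\bZ}{\mathbf Z}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bN}{\mathbf N}
\newcommand{\bP}{\mathbf P}
\newcommand{\bK}{\mathbf K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\ket}{\mathrm{k\acute{e}t}}
\newcommand{\klog}{\mathrm{klog}}
\newcommand{\ssm}{\smallsetminus}
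\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Geometric polarized log Hodge structures\\ via differentiable smoothings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a direct proof of the theorem of Fujisawa and Nakayama that the cohomology of a projective, vertical, exact and log smooth family over a base of log rank at most one is a polarized log Hodge structure. The proof applies the K\"ahler identities on a differentiable smoothing of a fiber. It uses neither mixed Hodge theory nor semistable reduction, and it works in every log rank.
\end{abstract}
{\renewcommand{\thefootnote}{}
\footnotetext{2020 {\it Mathematics Subject Classification}. Primary 32S35; Secondary 14A21, 14D07, 32G20.\\
{\it Key words}. Log Hodge structure, smoothing, K\"ahler identities.}}

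{\bf Contents}

\medskip

\S\ref{s:plh}. Polarized log Hodge structures

\S\ref{s:mt}. Main theorem

\S\ref{s:rev}. Review of log smooth families

\S\ref{s:sm}. Differentiable smoothings

\S\ref{s:forms}. Moderate forms and K\"ahler identities

\S\ref{s:pos}. Degeneration and positivity over a log point

\S\ref{s:pf}. Proof of Theorem \ref{t:main}

\section*{Introduction}

Let $f\colon X\to S$ be a morphism of fs log analytic spaces which is projective, vertical, exact and log smooth. Fujisawa and Nakayama proved that its higher direct images are polarized log Hodge structures when $S$ has log rank at most one (\cite{FN2} Theorem 2.6). We give a direct proof of this theorem. The hypothesis on the log rank is not needed, so we also obtain the general statement, which is recorded there as a conjecture.

For a log smooth base the result is due to Kato, Matsubara and Nakayama \cite{KMN}. The difficulty over a log point is that $X$ need not deform to a complex manifold. The known proof has three stages. For a strict semistable family, Fujisawa \cite{F1} constructs a product and a trace on a mixed Hodge complex and shows that they polarize the limiting mixed Hodge structure. In \cite{FN1} this structure is compared with log Betti cohomology. In \cite{FN2} the products, traces and Chern classes are matched, and semistable reduction gives the theorem. The same method, with \cite{F2} as input, covers semistable families of higher log rank \cite{FN3}. For degenerations over a disc, Chen \cite{C} has another construction of the polarized limit, by $D$-modules.

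We follow instead the classical proof for a compact K\"ahler manifold. Let $S$ be the standard log point. The local toric smoothings of $X$ can be glued by partitions of unity to compact differentiable manifolds $Z_t$, whose transition maps are holomorphic up to errors $O(|t|)$. An explicit potential gives $Z_t$ a metric which is K\"ahler up to similar errors. All the other quantities which occur are bounded by powers of $|\log t|$, so the errors can be discarded and the K\"ahler identities hold. The degeneration of the Hodge spectral sequence, the hard Lefschetz theorem and the positivity then follow from one elementary estimate for the resolvent of the Laplacian (Proposition \ref{p:res}). The pairing is the integral of a wedge product throughout. No weight filtration appears, and no theorem on nilpotent orbits is used. The main results quoted from log geometry are the Betti--de Rham comparison of \cite{IKN} and the topological description of $f^{\log}$ in \cite{NO}. Both hold without projectivity and say nothing about the Hodge filtration.

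Several ingredients have precedents. Differentiable and symplectic smoothings of normal crossing spaces are constructed in \cite{DY} and \cite{TMZ}. Chan, Leung and Ma \cite{CLM} glue resolutions attached to local log smoothings, in order to study deformations. Working with asymptotically holomorphic objects is familiar from Donaldson \cite{Do}, and the quotient of moderate by negligible families is Colombeau's device \cite{Co}. The passage from a log point to a general base in Section \ref{s:pf} is standard and follows \cite{D1}, \cite{IKN} and \cite{FN2}.

Sections \ref{s:plh} and \ref{s:mt} contain the definitions and the statement, and Section \ref{s:rev} collects background. We construct the smoothing in Section \ref{s:sm} and the metric in Section \ref{s:forms}. Section \ref{s:pos} treats a log point, and Section \ref{s:pf} finishes the proof.

\bigskip

\noindent{\sc Notation and Terminology.}
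We use the ringed space $\tau\colon(S^{\log},\cO_S^{\log})\to(S,\cO_S)$ of \cite{KN}, and the Kummer \'etale (k\'et) site $\varepsilon\colon S_{\ket}\to S$ and the sheaves $\cO_S^{\ket}$, $\cO_S^{\klog}$ of \cite{IKN}. Monoids are written multiplicatively, and $\overline M=M/M^\times$. A morphism $f\colon X\to S$ is {\it vertical} if, for each $x\in X$, every element of $\overline M_{X,x}$ divides one coming from $\overline M_{S,f(x)}$. An {\it fs log point} is an fs log analytic space with underlying space $\Spec\bC$. We put $i=\sqrt{-1}$.

\section{Polarized log Hodge structures}\label{s:plh}

We recall the definitions from \cite{KU} 2.4 and \cite{FN2} Section 1.

\begin{para}\label{plh}
Let $S$ be an fs log analytic space. Suppose given a local system $H_{\bZ}$ of free $\bZ$-modules of finite rank on $S^{\log}$ with unipotent local monodromy, a decreasing filtration $F$ of $H_{\cO}=\tau_*(\cO_S^{\log}\otimes H_{\bZ})$ by subbundles, and a nondegenerate bilinear form $(\ ,\ )$ on $H_{\bQ}$. We also write $F$ for the induced filtration of $\cO_S^{\log}\otimes H_{\bZ}$. These data form a {\it nonk\'et polarized log Hodge structure} ({\it nonk\'et PLH}) of weight $w$ if (1) below holds on $S$, and (2) and (3) hold after pullback to each point $s\in S$.

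\smallskip

(1) (Orthogonality.) $(F^p,F^{p'})=0$ for $p+p'>w$.

(2) (Positivity.) Let $o\in s^{\log}$, and let $h\colon\cO^{\log}_{s,o}\to\bC$ be a $\bC$-algebra homomorphism. If $a\mapsto\exp h(\log a)$ is close enough to the structure map $M_s\to\bC$, in the topology of pointwise convergence, then the specialization $F(h)$ is a Hodge structure of weight $w$ on $H_{\bZ,o}$ polarized by $(\ ,\ )$.

(3) (Griffiths transversality.) $(d\otimes1)F^p\subset\omega_s^{1,\log}\otimes F^{p-1}$ for all $p$.
\end{para}

\begin{para}\label{ketlocal}
A {\it PLH} is defined in the same way, with quasi-unipotent local monodromy and with $\cO_S^{\ket}$, $\cO_S^{\klog}$ in place of $\cO_S$, $\cO_S^{\log}$. The pullback by $\varepsilon$ of a nonk\'et PLH is a PLH. Being a PLH is a k\'et local property. Indeed, a Kummer morphism of fs log points identifies the stalks of $\cO^{\log}$ and of $\omega^{1,\log}$, and it does not change the meaning of ``close enough'', since every element of the larger monoid has a power in the smaller one.
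\end{para}

\section{Main theorem}\label{s:mt}

\begin{para}\label{setting}
Let $f\colon X\to S$ be projective, vertical, exact and log smooth, and let $L$ be a relatively ample line bundle. The rank $n$ of $\omega^1_{X/S}$ is locally constant on $X$. Treating its values separately, we assume that it is constant.

By \cite{NO} Section 5, $f^{\log}$ is a fiber bundle whose fibers are compact oriented topological manifolds of dimension $2n$. The orientation is the complex one where $f$ is strict. So
$$H^q_{\bZ}=R^qf^{\log}_*\bZ/(\text{torsion})$$
is a local system, and the trace $\Tr\colon H^{2n}_{\bQ}\to\bQ$ gives Poincar\'e duality. Let $l$ be the section of $H^2_{\bQ}$ defined by the first Chern class of $L$.

For $k\le n$, let $H^k_{\prim}$ be the kernel of $l^{n-k+1}$ on $H^k_{\bQ}$. Part (1) of the theorem below gives the Lefschetz decomposition $H^q_{\bQ}=\bigoplus l^jH^k_{\prim}$, where $k+2j=q$ and $0\le j\le n-k$. The form $(\ ,\ )$ on $H^q_{\bQ}$ is the one for which this sum is orthogonal and
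$$(l^ju,l^jv)=(-1)^{k(k-1)/2}\Tr(l^{n-k}uv)\qquad(u,v\in H^k_{\prim}).$$
\end{para}

\begin{thm}\label{t:main}
Let $f\colon X\to S$ be as in $\ref{setting}$, with $S$ any fs log analytic space.

$(1)$ For $k\le n$, the map $l^{n-k}\colon H^k_{\bQ}\to H^{2n-k}_{\bQ}$ is bijective.

$(2)$ The spectral sequence $E_1^{pq}=R^qf_{\ket*}\omega^p_{X/S,\ket}\Rightarrow R^{p+q}f_{\ket*}\omega^\bullet_{X/S,\ket}$ degenerates at $E_1$, and its terms are locally free of finite rank.

$(3)$ For every $q$, the triple
$$\bigl(H^q_{\bZ},\ (R^qf_{\ket*}\omega^{\ge p}_{X/S,\ket})_{p\in\bZ},\ (\ ,\ )\bigr)$$
is a PLH of weight $q$ on $S$.

If $f$ is saturated, the nonk\'et versions of $(2)$ and $(3)$ hold as well.
\end{thm}

In (3), Betti and de Rham cohomology are identified by \cite{IKN} Theorem (6.2), which is the k\'et form of \ref{comparison} below. The case of log rank at most one is \cite{FN2} Theorem 2.6 and Corollary 2.7.

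\section{Review of log smooth families}\label{s:rev}

\begin{para}\label{sat}
K\'et locally on $S$, the morphism $f$ becomes saturated (\cite{IKN} Proposition (A.4.3)). Suppose that it is saturated. Then it is flat with reduced fibers (\cite{K} (4.5), \cite{T2} Theorem II.4.2), and its base changes in the fs category have the usual fiber products as underlying spaces. The maps $\overline M{}^{\gp}_{S,f(x)}\to\overline M{}^{\gp}_{X,x}$ are injective with torsion-free cokernel (\cite{IKN} Lemma (A.4.1)).
\end{para}

\begin{para}\label{comparison}
For saturated $f$ we use the following comparison theorem (\cite{IKN} Section 5 and Theorem (6.3)). The local monodromy of $H^q_{\bZ}$ is unipotent, the sheaf $H^q_{\cO}=R^qf_*\omega^\bullet_{X/S}$ is locally free, and the natural maps
$(f^{\log})^{-1}\cO_S^{\log}\to\omega^{\bullet,\log}_{X/S}\leftarrow\tau^{-1}\omega^\bullet_{X/S}$
induce isomorphisms
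\begin{equation}\label{e:comp}
\cO_S^{\log}\otimes H^q_{\bZ}\ \cong\ R^qf^{\log}_*\omega^{\bullet,\log}_{X/S}\ \cong\ \cO_S^{\log}\otimes_{\cO_S}H^q_{\cO}.
\end{equation}
These respect products, since the two maps do. Let $F^pH^q_{\cO}$ be the image of $R^qf_*\omega^{\ge p}_{X/S}$. The class $l$ corresponds to a section of $F^1H^2_{\cO}$, because the exponential sequence represents it by a multiple of $d\log$ of a cocycle for $L$ (cf.\ \cite{D2} (2.2.5)).
\end{para}

\begin{para}\label{point}
From here to the end of Section \ref{s:pos}, $S$ is an fs log point, $f$ is saturated, and $X$ is connected. Put $P=\overline M_S$. If $P$ is trivial, then $X$ is a projective manifold with trivial log structure and all our assertions are classical. So we assume that $P^+=P\ssm\{1\}$ is not empty, and we fix generators $a_1,\dots,a_r\in P^+$ of $P$.

Fix $o\in S^{\log}$, and split $M_S=P\times\bC^\times$ so that the elements of $P$ have argument $0$ at $o$. Then $S$ is the origin $0$ of the toric variety $T=(\Spec\bC[P])_{\an}$. Let $T^\circ$ be the open torus of $T$. The ring $R=\cO^{\log}_{S,o}$ is the polynomial ring on the logarithms of a basis of $P^{\gp}$. So a specialization $h\colon R\to\bC$ is the same as an element of $\Hom(P^{\gp},\bC)$, and we write $h(a)$ for $h(\log a)$. Positivity concerns those $h$ for which all $\operatorname{Re}h(a_j)$ are sufficiently negative.

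Put $\Sigma=(f^{\log})^{-1}(o)$ and $H^k=H^k(\Sigma,\bC)$. Specializing \eqref{e:comp} gives ring isomorphisms
$$\sigma_h\colon H^\bullet_{\cO}\to H^\bullet,\qquad F(h)=\sigma_hF.$$
Both $\sigma_h$ and $\sigma_h^{-1}$ depend polynomially on $h$.
\end{para}

\begin{para}\label{model}
Each $x\in X$ has a neighborhood $U$ which is isomorphic over $S$ to an open subspace of the fiber $V_0$ of a toric morphism
$$V=(\Spec\bC[Q])_{\an}\to T,$$
where $Q\supset P$ is an fs monoid with the following properties.

\smallskip

(i) Every element of $Q$ divides an element of $P$.

(ii) $Q^{\gp}/P^{\gp}$ is free, with a basis given by elements $z_1,\dots,z_n\in Q$.

\smallskip

\noindent
To see this, use \ref{sat} to extend $P\to M_{X,x}$ to a section of $M_{X,x}\to\overline M_{X,x}$. Then adjoin units to complete a basis of $\omega^1_{X/S}$, as in the proof of \cite{K} (3.5). This gives $Q=\overline M_{X,x}\times\bZ^e$ for some $e$. Verticality gives (i), and (i) allows us to move any basis into $Q$.

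We call $V$, together with $U$ and the $z_j$, a {\it model}. The torus $G=\Hom(Q^{\gp}/P^{\gp},\bC^\times)=(\bC^\times)^n$ acts on $V$ over $T$. By (i), the functions $z_j$ identify the fiber $V_t$ with $(\bC^\times)^n$ for every $t\in T^\circ$.
\end{para}

The next lemma is Serre duality in our setting (cf.\ \cite{T1}).

\begin{lem}\label{l:dual}
The open set $X^\circ$ where $f$ is strict is dense in $X$. The space $H^{2n}$ is one-dimensional, and $\Tr\circ\,\sigma_h\colon H^{2n}_{\cO}\to\bC$ is independent of $h$; we call it $\Tr$ again. The pairing
$$H^k(X,\omega^{\ge p}_{X/S})\times H^{2n-k}(X,\omega^\bullet_{X/S}/\omega^{\ge n-p+1}_{X/S})\to\bC,\qquad(u,v)\mapsto\Tr(uv),$$
is perfect. In particular, $F^{n-p+1}H_{\cO}^{2n-k}$ is the annihilator of $F^pH^k_{\cO}$.
\end{lem}

\begin{proof}
We first show that $X^\circ$ is dense and that $X$ is Cohen--Macaulay with dualizing sheaf $\omega^n_{X/S}$. Base change by a local homomorphism $P\to\bN$ changes none of $X$, $X^\circ$ and $\omega^n_{X/S}$, so for this purpose we may take $P=t^{\bN}$. Then $X$ is reduced, and is locally the divisor $t=0$ in the Cohen--Macaulay variety $V$. This proves the density. By (i), the support of the divisor is the whole toric boundary. Hence $dt\wedge d\log z_1\wedge\dots\wedge d\log z_n$ generates the canonical sheaf of $V$ along $U$, and by adjunction $d\log z_1\wedge\dots\wedge d\log z_n$ generates the dualizing sheaf of $U$. These local identifications are the tautological one on the manifold $X^\circ$, so they glue.

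By Serre duality, $H^n(X,\omega^n_{X/S})$ is a line. It maps onto $H^{2n}_{\cO}$, which is nonzero because $\Sigma$ is compact and oriented. So this map is bijective. Now $\Tr\circ\,\sigma_h$ is given by a polynomial in $h$ without zeros, which is constant. Serre duality for the bundles $\omega^j_{X/S}$ and the five lemma show that the pairing is perfect.
\end{proof}

\section{Differentiable smoothings}\label{s:sm}

In this section we glue the models.

\begin{para}
Let $V$ be a model. Embed it in some $\bC^D$ by generators of $Q$, so that $G$ acts linearly. Let $\cC$ be the sheaf of {\it smooth} functions on $V$, that is, of local restrictions of complex-valued $C^\infty$ functions on $\bC^D$. Let $\cI\subset\cC$ be the ideal generated by the functions $a_j$ and $\bar a_j$.

For $x\in U$ and $m\in M_{X,x}$, a {\it holomorphic lift} of $m$ is a germ $\tilde m\in M_{V,x}\subset\cO_{V,x}$ restricting to $m$. A {\it lift} of $m$ is an element of $(1+\cI_x)\tilde m$. This set does not depend on $\tilde m$. Note that lifts can be patched by a smooth partition of unity.

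A {\it smoothing} of an open set $U\subset X$ is a Hausdorff space $Z$ over $T$ with fiber $U$ over $0$, equipped with a sheaf of functions $\cC$ and with a set of lifts in $\cC_x$ for each $x\in U$ and $m\in M_{X,x}$, such that these data are locally isomorphic to those of a model. Isomorphisms are required to be over $T$ and to fix the points of $X$. We regard a model as a smoothing by discarding $V_0\ssm U$.
\end{para}

\begin{lem}\label{l:local}
Let $x\in X$ lie in a smoothing $Z$ and in a model $V$. Let $z'_j$ be lifts to $Z$ of the elements $z_j\in M_{X,x}$. Then there is a unique isomorphism of germs of smoothings $\theta\colon(Z,x)\to(V,x)$ with $\theta^*z_j=z'_j$.
\end{lem}

\begin{proof}
The $z'_j$ determine $\theta$ over $T^\circ$, hence everywhere by density. For the existence we may assume that $Z$ is a model $V'$.

Suppose first that the lifts are holomorphic. The homomorphism $Q^{\gp}\to M^{\gp}_{V',x}$ which fixes $P$ and sends $z_j$ to $z'_j$ maps $Q$ into $M_{V',x}$, since $\overline M_{V',x}=\overline M_{X,x}$. It defines a strict morphism $(V',x)\to(V,x)$ over $T$ which is the identity on $X$. By Nakayama's lemma this is a closed immersion. Both germs are normal of the same dimension, so it is an isomorphism.

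We are thus reduced to the case $Z=V$ and $z'_j=e^{\xi_j}z_j$ with $\xi_j\in\cI_x$. Extend $\xi=(\xi_j)$ smoothly to a neighborhood of $x$ in $\bC^D$, and put
$$\theta(v)=e^{\xi(v)}\cdot v,$$
using the action of $G$. Its differential at $x$ is $1+\mu\circ d\xi$, where $\mu\colon\operatorname{Lie}G\to\bC^D$ is the differential of the orbit map of $x$. The orbit lies in $V_0$, where $\xi$ vanishes, so $d\xi\circ\mu=0$. Hence the differential is unipotent, and $\theta$ is a local diffeomorphism of $\bC^D$. It moves each point within its $G$-orbit, so it induces an automorphism of $(V,x)$ over $T$ fixing the points of $X$. It changes a smooth function by an element of $\cI$, by Taylor's formula, and it multiplies each element of $Q$ by an element of $1+\cI$. Therefore it preserves lifts.
\end{proof}

\begin{prop}\label{p:smoothing}
There is a smoothing $Z$ of $X$ which is proper over a neighborhood of $0$ in $T$.
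\end{prop}

\begin{proof}
We use the usual method for gluing germs along compact sets (cf.\ \cite{WB}). Recall that a local homeomorphism of Hausdorff spaces which is injective on a compact set is injective on a neighborhood of it.

Let $E,E'\subset X$ be compact, with $E$ contained in a smoothing $Z$ and $E'$ in a model $V$. We construct a smoothing containing $E\cup E'$. A partition of unity gives lifts of the $z_j$ on a neighborhood of $E\cap E'$ in $Z$. By Lemma \ref{l:local}, they define an open embedding of smoothings $\theta$ from a smaller neighborhood into $V$. Choose an open neighborhood $W$ of $E\cap E'$ which is relatively compact in the domain of $\theta$. The closed subsets $\partial W\cap E$ and $\partial W\cap\theta^{-1}(E')$ of $\partial W$ are disjoint. So $\partial W=B\cup B'$ with $B,B'$ compact, $B\cap E=\emptyset$ and $\theta(B')\cap E'=\emptyset$.

Glue $Z\ssm B$ to $V\ssm\theta(B')$ along $\theta|_W$. The graph of $\theta|_W$ is closed in the product of these two spaces, so the result is Hausdorff. Its fiber over $0$ maps to $X$ by a local homeomorphism which is injective on $E\cup E'$, hence on an open neighborhood of $E\cup E'$. Discarding the rest of that fiber, we get the required smoothing.

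By induction on a finite cover of $X$ by compact subsets of models, $X$ has a smoothing. Take a relatively compact open neighborhood $O$ of $X$ in it. The image of $\partial O$ in $T$ is a compact set not containing $0$, and $O$ is proper over its complement.
\end{proof}

We fix such a $Z$. For $t\in T^\circ$ near $0$, the fiber $Z_t$ is a compact $C^\infty$ manifold of dimension $2n$.

\section{Moderate forms and K\"ahler identities}\label{s:forms}

\begin{para}\label{sequence}
Let $\nu$ run through an infinite set of positive integers. Suppose given $h_\nu\in\Hom(P^{\gp},\bR)$ and a constant $c$ such that
\begin{equation}\label{e:growth}
-\nu^c\le h_\nu(a_j)\le-\nu\qquad(1\le j\le r).
\end{equation}
For instance, one can take $-\nu$ times a local homomorphism $P\to\bN$. All statements below are for large $\nu$. Put $t_\nu=\exp h_\nu\in T^\circ$ and $Z_\nu=Z_{t_\nu}$. Passing to a subsequence, we assume that the $t_\nu$ are distinct. They converge to $o$ in $T^{\log}$.

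In each model, the set
$$\widehat Z=\Sigma\sqcup\coprod_\nu Z_\nu$$
is the part of $V^{\log}$ lying over the compact set $\{o\}\cup\{t_\nu\}_\nu$, and we give it the induced topology. This is independent of the model, since the ratio of two lifts is continuous and equals $1$ on $X$. The space $\widehat Z$ is compact Hausdorff. So every neighborhood of $\Sigma$ contains almost all $Z_\nu$.
\end{para}

\begin{para}\label{moderate}
A model gives local coordinates $w_j=\log z_j$ on $Z_\nu$. Let $O\subset\widehat Z$ be open, and let $\alpha=(\alpha_\nu)$ be a sequence of $C^\infty$ forms or tensors on the $O\cap Z_\nu$. We call $\alpha$ {\it moderate} if, on each compact subset of $O$ lying in a model, each partial derivative in $w,\bar w$ (of order $\ge0$) of each coefficient is $O(\nu^N)$ for some $N$. We call it {\it negligible} if each such derivative is $O(\nu^{-N})$ for all $N$. The same words apply to sequences of numbers, and $\bK$ denotes the ring of moderate sequences of complex numbers modulo negligible ones.

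The vector fields $\partial/\partial w_j$ and $\partial/\partial\bar w_j$ come from the action of $G$, so they preserve $\cC$ and $\cI$. We deduce the following.

\smallskip

(1) Smooth functions on $Z$ are moderate. Sections of $\cI$ are negligible, by the upper bound in \eqref{e:growth}.

(2) If $\tilde m$ is a lift, then near a point of $\Sigma$ each branch of $\log\tilde m$ is moderate and $O(\nu^c)$. It suffices to check this for $\tilde m\in Q$. The derivatives are then constant. By \ref{model} (i) we have $\tilde m\tilde m'=a\in P$ for some $\tilde m'\in Q$, so locally $C^{-1}a(t_\nu)\le|\tilde m|\le C$, and the lower bound in \eqref{e:growth} applies.

(3) The functions $z'_j$ of a second model are lifts. Hence the Jacobian matrix of $(w',\bar w')$ with respect to $(w,\bar w)$ has entries in $\cC$, and $\partial w'_j/\partial\bar w_k\in\cI$. So moderateness and negligibility can be tested in any one model, and the complex structures which two models define on $Z_\nu$ differ by a negligible tensor. In particular, they orient $Z_\nu$.

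\smallskip

Let $\cA^\bullet$ be the restriction to $\Sigma$ of the sheaf of moderate forms modulo negligible forms. It is a sheaf of differential graded $\bK$-algebras with a complex conjugation. By (3), it has a decomposition into types $\cA^{p,q}$, with $d=\partial+\bar\partial$. Put $F^p\cA=\bigoplus_{p'\ge p}\cA^{p',q}$.

Smooth functions of the point of $Z$ and of the $z_j/|z_j|$ provide moderate partitions of unity. Hence the $\cA^{p,q}$ are fine, and $A=\Gamma(\Sigma,\cA)$ consists of the moderate sequences of global forms on the $Z_\nu$, modulo negligible ones. By (2), $Z_\nu$ is covered by a fixed number of coordinate regions of volume $O(\nu^{cn})$. So integration defines a map $\int\colon A^{2n}\to\bK$. It vanishes on $dA$ by Stokes' theorem.
\end{para}

\begin{para}\label{phi}
In a model, sections of $\omega^{\bullet,\log}_{V/T}$ restrict to holomorphic forms on the $Z_\nu$. These are moderate, and multiples of elements of $P^+$ give negligible forms. Passing to the quotient, we obtain a homomorphism of filtered differential graded algebras
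$$\phi\colon\omega^{\bullet,\log}_{X/S}|_\Sigma\to\cA^\bullet.$$
It sends a unit of $\cO_X$ to any of its lifts, and $\log m$ to the logarithm of any lift of $m$. Such sections and their differentials generate the source, so $\phi$ does not depend on the model. It is linear with respect to $(h_\nu)_\nu\colon R\to\bK$. By \eqref{e:comp}, it induces a homomorphism of $\bK$-algebras
$$\phi\colon\bK\otimes H^\bullet_{\cO}\cong\bK\otimes H^\bullet\to H^\bullet(A),$$
where the isomorphism is $(\sigma_{h_\nu})_\nu$. On $H^\bullet$ it is induced by $\bC\to\cA^\bullet$, so it commutes with conjugation. The image of an element of $\bK\otimes F^pH^\bullet_{\cO}$ is represented by a closed element of $F^pA$. Moreover,
\begin{equation}\label{e:trace}
\textstyle\int\phi(u)=\Tr(u)\qquad(u\in\bK\otimes H^{2n}).
\end{equation}
Indeed, by Lemma \ref{l:dual}, $H^{2n}$ is spanned by the class of a $C^\infty$ form $\beta$ with compact support in a small ball $B\subset X^\circ$. Near $B$ we have $Z\cong B\times T$ by Lemma \ref{l:local}. Pullback by the projection maps the $C^\infty$ de Rham complex of $B$ to $\cA^\bullet|_B$, compatibly with the constants. Thus $\phi[\beta]$ is represented by the constant sequence $\beta$, and both sides of \eqref{e:trace} equal $\int_B\beta$.
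\end{para}

\begin{prop}\label{p:kahler}
The class $\phi(l)$ contains an element $\kappa\in A^{1,1}$ with the following property. Near each point of $X$, it is represented by forms on the $Z_\nu$ which are K\"ahler for the complex structure of a model, and whose metrics are moderate with moderate inverses.
\end{prop}

\begin{proof}
Take an embedding $\iota\colon X\to\bP$ in a projective space by a power of $L$. Let $\eta$ be the multiple of the Fubini--Study form whose class restricts to $c_1(L)$. Locally $\iota$ extends to a holomorphic map $\tilde\iota$ on a model, and the coordinates of two extensions are congruent modulo $\cI$. So pullback by $\tilde\iota$ gives a well-defined map $\iota^*$ from the $C^\infty$ de Rham complex of $\bP$ to $\cA^\bullet$, compatible with the constants. Hence $\iota^*\eta$ represents $\phi(l)$.

Choose finitely many models $(V_\lambda,U_\lambda,z_{\lambda j})$ and $C^\infty$ functions $\rho_\lambda\ge0$ on $\bP$ such that $X\cap\supp\rho_\lambda\subset U_\lambda$ and $\sum\rho_\lambda=1$ on $X$. Put
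$$\psi=\sum_{\lambda,j}\iota^*\rho_\lambda\cdot(\log|z_{\lambda j}|)^2\in A^0,\qquad
\kappa=\iota^*\eta+\nu^{-2c-1}\,i\partial\bar\partial\psi.$$
Then $\kappa$ also represents $\phi(l)$.

Near $x\in X$, work in one model $V$. Replace $\iota$ by $\tilde\iota$ and, for $x\in\supp\rho_\lambda$, replace $z_{\lambda j}$ by a holomorphic lift $\tilde z_{\lambda j}$. We get moderate representatives $\tilde\psi$ and $\tilde\kappa$, and $\tilde\kappa$ is a closed real $(1,1)$-form. For a tangent vector $\zeta$ of type $(1,0)$ to $Z_\nu$, let $|\zeta|$ be its Euclidean length in the coordinates $w$, and let $|\zeta|_\eta$ be the length of $\tilde\iota_*\zeta$.

The functions $\log|\tilde z_{\lambda j}|$ are pluriharmonic and $O(\nu^c)$. For each $\lambda$, the $d\log\tilde z_{\lambda j}$ form a frame of $\omega^1_{V/T}$ near $x$. The differential and the Levi form of $\rho_\lambda\circ\tilde\iota$ are $O(|\zeta|_\eta)$ and $O(|\zeta|^2_\eta)$. By the Leibniz rule, there are therefore positive constants $\delta,C,C'$, independent of $\nu$, such that near $x$
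\begin{align*}
\partial\bar\partial\tilde\psi(\zeta,\bar\zeta)
&\ge2\delta|\zeta|^2-C\nu^c|\zeta|\,|\zeta|_\eta-C\nu^{2c}|\zeta|_\eta^2\\
&\ge\delta|\zeta|^2-C'\nu^{2c}|\zeta|_\eta^2.
\end{align*}
For large $\nu$, the Hermitian form of $\tilde\kappa$ is thus at least $\delta\nu^{-2c-1}|\zeta|^2$.
\end{proof}

\begin{para}\label{identities}
Patch finitely many of these local K\"ahler metrics by a smooth partition of unity on $Z$. We get Riemannian metrics $g=(g_\nu)$ on the $Z_\nu$, with $g$ and $g^{-1}$ moderate. Let $\Delta=dd^*+d^*d$ be their Laplacians and $\|\ \|$ their $L^2$-norms. For $\alpha\in A$, the sequence $\|\alpha\|$ is moderate and well defined up to a negligible sequence. Inequalities between such norms are understood up to negligible terms.

By \ref{moderate} (3), $g$ differs negligibly from each of the local K\"ahler metrics. So $g$ and the local metric induce the same pointwise inner product and the same operators $d^*$ and $\Delta$ on $\cA$. Consequently {\it the local identities of K\"ahler geometry hold in $\cA$, and hence in $A$}. In particular, different types are orthogonal, $\Delta$ preserves types and commutes with $\kappa\wedge$, and
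$$\Delta=2(d\bar\partial^*+\bar\partial^*d),$$
where $\bar\partial^*$ is the component of $d^*$ of type $(0,-1)$.
\end{para}

\begin{lem}\label{l:elliptic}
A sequence $\alpha$ of $C^\infty$ forms on the $Z_\nu$ is moderate (resp.\ negligible) if and only if $\|\Delta^j\alpha\|$ is so for every $j\ge0$.
\end{lem}

\begin{proof}
The necessity is clear. For the converse, fix an order of differentiation $k$ and an integer $J$ with $2J>k+n$. By compactness and the continuity of the action of $G$, each point of $Z_\nu$ is the center of a $w$-ball of fixed radius lying in one of finitely many compact subsets of models. Make a linear change of coordinates so that $g$ is Euclidean at the center; this change and its inverse are bounded by a power of $\nu$. Then multiply the coordinates by $\nu^N$ and the metric by $\nu^{2N}$. Since $g$ is moderate, for $N$ large the new metrics on the unit ball tend to the Euclidean one in $C^{2J+2}$, uniformly in the center. The interior elliptic estimate and the Sobolev inequality on that ball therefore hold with uniform constants. Undoing the rescaling, we find that the derivatives of $\alpha$ of order at most $k$ at the center are bounded by $\nu^{N'}\sum_{j\le J}\|\Delta^j\alpha\|$, with $N'$ depending only on $k$.
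\end{proof}

The following operator takes the place of the harmonic projection.

\begin{prop}\label{p:res}
For each $N>0$, the operator $1+\nu^{2N}\Delta$ is bijective on $A$. Its inverse $\Pi_N$ has the following properties.

$(1)$ It preserves types, and commutes with $d$, with $\kappa\wedge$ and with conjugation.

$(2)$ If $\alpha\in F^pA$ is closed, then $\alpha-\Pi_N\alpha\in d(F^pA)$.

$(3)$ $\|\Pi_Nd\gamma\|\le\nu^{-N}\|\gamma\|$ for all $\gamma\in A$.
\end{prop}

\begin{proof}
On the compact manifold $Z_\nu$, the operator $1+\nu^{2N}\Delta$ is bijective on $C^\infty$ forms. If it maps $\beta$ to $\gamma$, then
$$\|\beta\|^2+\nu^{2N}(\|d\beta\|^2+\|d^*\beta\|^2)=\langle\gamma,\beta\rangle,$$
so $\|\beta\|\le\|\gamma\|$ and $\|d\beta\|\le\nu^{-N}\|\gamma\|$. In the same way $\|\Delta^j\beta\|\le\|\Delta^j\gamma\|$. By Lemma \ref{l:elliptic}, the inverse preserves moderate sequences and negligible sequences, so it acts on $A$. Now (1) holds because $\Delta$ has these properties, and (3) follows. In (2), $\Pi_N\alpha$ is closed and lies in $F^pA$, and $\alpha-\Pi_N\alpha=2\nu^{2N}d\bar\partial^*\Pi_N\alpha$.
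\end{proof}

\section{Degeneration and positivity over a log point}\label{s:pos}

We keep the assumptions of \ref{point}.

\begin{prop}\label{p:deg}
The maps $H^k(X,\omega^{\ge p}_{X/S})\to H^k_{\cO}$ are injective. That is, the Hodge spectral sequence degenerates at $E_1$.
\end{prop}

\begin{proof}
Suppose that $u\ne0$ is in the kernel. By Lemma \ref{l:dual}, there is $v\in H^{2n-k}(X,\omega^\bullet_{X/S}/\omega_{X/S}^{\ge n-p+1})$ with $\Tr(uv)=1$. Take any sequence as in \ref{sequence} and apply the filtered map $\phi$. The image of $u$ is represented by an exact form $\alpha=d\gamma\in F^pA$. The image of $v$ is represented by a form $\beta\in A$ with $d\beta\in F^{n-p+1}A$. Since $F^{n+1}A=0$, Stokes' theorem gives $\int d(F^pA)\wedge\beta=0$. By \eqref{e:trace} and Proposition \ref{p:res},
$$1=\Bigl|\int\alpha\wedge\beta\Bigr|=\Bigl|\int\Pi_N\alpha\wedge\beta\Bigr|\le\nu^{-N}\|\gamma\|\,\|\beta\|.$$
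For large $N$ the right side tends to $0$, a contradiction.
\end{proof}

\begin{prop}\label{p:pos}
If all $\operatorname{Re}h(a_j)$ are sufficiently negative, the following hold for every $k$, $p$, $q$ and every $u\in F^p(h)\cap\overline{F^q(h)}\subset H^k$.

{\rm(a)} If $p+q=k+1$, then $u=0$.

{\rm(b)} If $p+q=k\le n$, $l^{n-k+1}u=0$ and $u\ne0$, then
$$i^{p-q}(-1)^{k(k-1)/2}\Tr(l^{n-k}u\bar u)>0.$$
\end{prop}

\begin{proof}
{\it Step 1: choice of a sequence.}
The ring automorphism $\sigma_{h+y}\sigma_h^{-1}$ of $H^\bullet$ preserves $l$ and $\Tr$, and is polynomial in $y$. For $y\in\Hom(P^{\gp},2\pi i\bZ)=\pi_1(S^{\log})$ it is a monodromy transformation, hence real. So it is real for all purely imaginary $y$. It is therefore enough to treat real $h$.

The set $Y$ of real $h$ for which (a) or (b) fails is semialgebraic, by the Tarski--Seidenberg theorem. Suppose that the proposition is false. Then
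$$\varrho\mapsto\inf\{\textstyle\max_j|h(a_j)|\ :\ h\in Y,\ h(a_j)\le-\varrho\text{ for all }j\}$$
is a finite semialgebraic function, so it has polynomial growth (\cite{BCR} Proposition 2.6.1). Hence $Y$ contains a sequence $h_\nu$ satisfying \eqref{e:growth}. (In log rank one, $Y$ contains a half-line and we simply take $h_\nu=-\nu$.)

We apply Section \ref{s:forms} to this sequence. After passing to a subsequence, the same condition fails for all $\nu$ with the same $k,p,q$. Let $u_\nu$ be a counterexample of length one, for a fixed norm on $H^k$, and put $u=(u_\nu)\in\bK\otimes H^k$.

\smallskip

{\it Step 2: choice of representatives.}
The sequences $\sigma_{h_\nu}^{-1}u_\nu\in F^pH^k_{\cO}$ and $\sigma_{h_\nu}^{-1}\bar u_\nu\in F^qH^k_{\cO}$ are moderate. By \ref{phi}, the class $\phi(u)$ has representatives $\alpha\in F^pA$ and $\alpha'\in\overline{F^qA}$. Write $\alpha-\alpha'=d\gamma$. In case (b), write also $\kappa^{n-k+1}\wedge\alpha=d\gamma'$; in case (a), put $\gamma'=0$. By Poincar\'e duality, there is a bounded sequence $v=(v_\nu)$ in $H^{2n-k}$ with $\Tr(u_\nu v_\nu)=1$. Let $\beta$ represent $\phi(v)$.

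Choose $b>0$ such that $\|\beta\|$, $\|\gamma\|$ and $\|\gamma'\|$ are $o(\nu^b)$. Now replace $\alpha$ and $\alpha'$ by their images under $\Pi_{2b}$. By Proposition \ref{p:res}, they still represent $\phi(u)$ and lie in $F^pA$ and $\overline{F^qA}$. From $\int\alpha\wedge\beta=1$ we get $\|\alpha\|\ge\nu^{-b}$. In particular, negligible terms are $o(\|\alpha\|)$ and $o(\|\alpha\|^2)$. Proposition \ref{p:res} (3) gives
\begin{equation}\label{e:small}
\|\alpha-\alpha'\|=o(\|\alpha\|)\quad\text{and, in case (b),}\quad\|\kappa^{n-k+1}\wedge\alpha\|=o(\|\alpha\|).
\end{equation}

{\it Step 3: conclusion.}
In case (a), $\alpha$ and $\alpha'$ have no type in common. So $\|\alpha-\alpha'\|\ge\|\alpha\|$, contrary to \eqref{e:small}.

In case (b), their only common type is $(p,q)$. Let $\alpha_0$ be the pointwise primitive part of the $(p,q)$-component of $\alpha$. On a Hermitian vector space of dimension $n$, the operator $\kappa^{n-k+1}\wedge$ is bounded below on the orthogonal complement of the primitive $k$-forms, by a positive constant depending only on $n$. So \eqref{e:small} gives $\|\alpha-\alpha_0\|=o(\|\alpha\|)$. Put $\epsilon=i^{p-q}(-1)^{k(k-1)/2}$. By \eqref{e:trace} and the pointwise Hodge--Riemann identity for primitive forms,
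\begin{align*}
\epsilon\Tr(l^{n-k}u\bar u)
&=\epsilon\int\kappa^{n-k}\wedge\alpha\wedge\bar\alpha\\
&=(n-k)!\,\|\alpha_0\|^2+o(\|\alpha\|^2)
=\bigl((n-k)!+o(1)\bigr)\|\alpha\|^2.
\end{align*}
The left side is a sequence of real numbers. It is thus positive for large $\nu$, contrary to the choice of $u_\nu$.
\end{proof}

\begin{cor}\label{c:point}
The maps $l^{n-k}\colon H^k\to H^{2n-k}$ $(k\le n)$ are bijective. For $h$ as in Proposition $\ref{p:pos}$ and every $k$, the filtration $F(h)$ is a Hodge structure of weight $k$ on $H^k$ polarized by $(\ ,\ )$.
\end{cor}

\begin{proof}
Put $b_k=\dim H^k=b_{2n-k}$ and $f_k^p=\dim F^pH^k_{\cO}$. Let $p+q=k+1$. By Lemma \ref{l:dual}, and by (a) in degree $2n-k$,
$$f^p_k+f^q_k=2b_k-\bigl(f_{2n-k}^{n-p+1}+f_{2n-k}^{n-q+1}\bigr)\ge b_k.$$
With (a) in degree $k$, this gives $H^k=F^p(h)\oplus\overline{F^q(h)}$. So $F(h)$ is a Hodge structure. The real class $l\in F^1(h)$ has type $(1,1)$. For $k\le n$, the kernel of $l^{n-k}$ on $H^k$ is therefore a Hodge substructure, and it is zero by (b). Hence $l^{n-k}$ is bijective, and the Lefschetz decomposition is a decomposition of Hodge structures. The first Riemann relation holds on each summand because $F^{n+1}=0$, and the second is (b).
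\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:pf}

Let $S$ be arbitrary again. In \ref{free}--\ref{GT} we assume that $f$ is saturated and prove the nonk\'et statements. The results of Section \ref{s:pos} apply to each connected component of each fiber.

\begin{para}\label{free}
We prove (2) by Deligne's length argument (\cite{D1} Th\'eor\`eme 5.5). Let $s\in S$, and put $h^{pq}=\dim H^q(X_s,\omega^p_{X_s/s})$. As $f$ is proper and flat, $Rf_*\omega^p_{X/S}$ is represented near $s$, compatibly with base change, by a complex of free modules of ranks $h^{pq}$ whose differentials vanish at $s$.

Let $S'$ be an infinitesimal neighborhood of $s$, of length $e$, with the induced log structure, and let $X'=X\times_SS'$. Then $H^q(X',\omega^p_{X'/S'})$ has length at most $eh^{pq}$. On the other hand, by \ref{comparison} for $X'\to S'$ and Proposition \ref{p:deg}, the module $H^k(X',\omega^\bullet_{X'/S'})$ is free of rank $\sum_{p+q=k}h^{pq}$. So all these bounds are attained, and over $S'$ the differentials of the above complexes and those of the Hodge spectral sequence vanish.

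This holds for all $S'$. By Krull's intersection theorem, the sheaves $R^qf_*\omega^p_{X/S}$ are locally free and commute with base change, and the spectral sequence degenerates over $S$. Hence the $R^qf_*\omega^{\ge p}_{X/S}$ are subbundles of $H^q_{\cO}$, and they commute with base change.
\end{para}

\begin{para}
Part (1) can be checked on stalks, so it follows from Corollary \ref{c:point}. By \ref{free}, that corollary also gives the positivity and the nondegeneracy of $(\ ,\ )$.

We prove the orthogonality over $S$. The isomorphism $l^{n-k}\colon H^k_{\cO}\to H^{2n-k}_{\cO}$ maps $F^p$ into $F^{p+n-k}$. These subbundles have the same rank by Corollary \ref{c:point}, so the inverse also respects the filtrations. The Lefschetz components of a class are obtained from it by sums of composites of $l$ and of these inverses. Therefore, if $\sum l^ju_j\in F^pH^q_{\cO}$ and $\sum l^jv_j\in F^{p'}H^q_{\cO}$ with $u_j,v_j$ primitive, then $u_j\in F^{p-j}$ and $v_j\in F^{p'-j}$. Thus
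$$l^{n-(q-2j)}u_jv_j\in F^{n+p+p'-q}H^{2n}_{\cO},$$
which is zero when $p+p'>q$.
\end{para}

\begin{para}\label{GT}
For the Griffiths transversality we may take $S$ to be an fs log point, and we argue as Katz and Oda do in \cite{KO}. Let $\nabla$ be the connecting homomorphism of
$$0\to\omega^1_S\otimes\omega^\bullet_{X/S}[-1]\to\omega^\bullet_X/(\omega^2_S\wedge\omega_X^{\bullet-2})\to\omega^\bullet_{X/S}\to0.$$
Truncating in degrees $\ge p$ shows that $\nabla F^p\subset\omega^1_S\otimes F^{p-1}$. After tensoring with $\cO_X^{\log}$, this sequence receives a map from the pullback of
$$0\to\omega_S^{1,\log}[-1]\to[\cO_S^{\log}\overset d\to\omega_S^{1,\log}]\to\cO_S^{\log}\to0.$$
Hence \eqref{e:comp} identifies $\nabla$ with $d\otimes1$ on $H^q_{\cO}$, and the transversality follows by the Leibniz rule. This proves the nonk\'et statements.
\end{para}

\begin{para}
It remains to pass to the k\'et site. The local systems $H^q_{\bZ}$, with their products and traces, are compatible with k\'et base change (cf.\ \cite{KjN} Proposition 5.1). By \ref{ketlocal} and \ref{sat}, we may therefore assume that $f$ is saturated.

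Let $S'\to S$ be k\'et and let $f'\colon X'\to S'$ be the base change. We have $R\varepsilon_*\cO_{X'}^{\ket}=\cO_{X'}$ (\cite{IKN} Proposition (3.7) (5)). So the restriction of $R^qf_{\ket*}\omega^{\ge p}_{X/S,\ket}$ to the open subsets of $S'$ is $R^qf'_*\omega^{\ge p}_{X'/S'}$. By \ref{free}, this is the pullback of the vector bundle $R^qf_*\omega^{\ge p}_{X/S}$. The same holds with $\omega^p$ in place of $\omega^{\ge p}$. Thus the k\'et spectral sequence and the k\'et triple are the pullbacks by $\varepsilon$ of the nonk\'et ones, and Theorem \ref{t:main} is proved. \qed
\end{para}

\begin{rem}
An example of Kato (\cite{FN3} Section 4) shows that, in higher log rank, positivity cannot be tested on morphisms from the standard log point: it may fail along a ray of irrational slope. This causes no difficulty above, because the $h_\nu$ in \eqref{e:growth} are arbitrary real points.
\end{rem}

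\end{document}
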